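\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\gw}{\omega}
\newcommand{\ga}{\alpha}
\newcommand{\gl}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\N}{\nabla}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
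\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Pluriclosed flow beyond Bismut-flat backgrounds]{Global convergence of pluriclosed flow beyond Bismut-flat backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that pluriclosed flow does not increase the length of paths in an Aeppli class, measured by the supremum norm of one-form potentials. It follows that in the class of a Bismut Hermitian-Einstein metric, or of any steady soliton, finite-time singularities are the only obstruction to exponential convergence. We exclude such singularities under a condition which includes the Bismut-flat and K\"ahler Calabi-Yau cases and many others. This gives convergence with arbitrary initial data on all Hopf surfaces of class $1$, and on all Bismut Hermitian-Einstein threefolds with $b_1=b_2=0$, including the non-flat examples on $S^3\times S^3$. We also obtain global existence on every compact complex surface with $c_1=0$, and the conjectured collapsing behavior on non-K\"ahler properly elliptic, Kodaira and Inoue surfaces.
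\end{abstract}


\maketitle

\section{Introduction}

On a compact K\"ahler manifold with $c_1=0$, each K\"ahler class contains one Ricci-flat metric \cite{Yau}, and this metric attracts the entire class under K\"ahler-Ricci flow \cite{Cao}. For a pluriclosed metric $\gw$ on a compact complex manifold $(M^{2n},J)$, the role of the Ricci form is taken by the Bismut-Ricci form $\rho_B$, and that of the K\"ahler class by the Aeppli class $[\gw]\in H^{1,1}_A$. The metric is called \emph{Bismut Hermitian-Einstein} if $\rho_B=0$. Such metrics are fixed points of the pluriclosed flow of Streets and Tian \cite{ST1},
\begin{align*}
\del_t\gw=-\rho_B^{1,1}.
\end{align*}
More generally, $\hat\gw$ is a \emph{steady soliton} if it evolves as $\Phi_t^*\hat\gw$ for a one-parameter group of biholomorphisms $\Phi_t$. We normalize $\Phi_t$ as in \S\ref{ss:solitons}, so that it is trivial in the Bismut Hermitian-Einstein case. Throughout, manifolds are connected, and $c_1=0$ refers to de Rham cohomology.

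Garcia-Fernandez, Jordan and Streets \cite{GJS} asked whether the flow must converge to a Bismut Hermitian-Einstein metric when there is one. They proved convergence when $M$ carries a Bismut-\emph{flat} metric $\gw_F$ and the initial metric satisfies $[\del\gw_0]=[\del\gw_F]\in H^{2,1}_{\delb}$ \cite[Theorem 1.2]{GJS}. The cohomological hypothesis was removed for finite fundamental group by Barbaro \cite{Barbaro}, for compact Lie groups by Lauret \cite{Lauret}, and in general in \cite{Flat}. Streets \cite{StK} recently settled the K\"ahler Calabi-Yau case. There are also solitons which are neither flat nor K\"ahler, such as those on Hopf surfaces \cite{StSol,SU} and the Bismut Hermitian-Einstein threefolds of Apostolov, Lahdili and Lee \cite{ALL}. For such backgrounds the results we know of concern either symmetric initial data \cite{SU} or small perturbations \cite{Lee}.

Our main theorem replaces flatness by a much weaker condition. We call an Aeppli class \emph{admissible} if it contains a metric which is K\"ahler along a holomorphic distribution $\DD$, and the curvature of $T^{1,0}/\DD$ is bounded above by an exact form (Definition \ref{d:adm}). Bismut-flat manifolds are admissible with $\DD=0$, and K\"ahler manifolds with $\DD=T^{1,0}$. Further examples are given in \S\ref{ss:adm}.

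\begin{thm}\label{t:main}
Let $(M^{2n},J)$ be a compact complex manifold with $c_1(M)=0$. Let $\hat\gw$ be a Bismut Hermitian-Einstein metric, or more generally a steady soliton, whose Aeppli class is admissible. For every pluriclosed metric $\gw_0\in[\hat\gw]$, the solution $\gw_t$ to pluriclosed flow exists on $[0,\infty)$, and there is a biholomorphism $\Psi$ such that
\begin{align*}
\Phi_{-t}^*\gw_t\longrightarrow\Psi^*\hat\gw\qquad\text{exponentially in }C^\infty.
\end{align*}
In particular, $\hat\gw$ is the only steady soliton in its class, up to biholomorphism.
\end{thm}

The theorem does not construct solitons. On a Bismut-flat manifold every positive Aeppli class contains a flat metric, by \cite{Flat}, so there it applies to all initial data and supplies an exponential rate. It also applies to all initial data in the following non-flat cases.

\begin{cor}\label{c:main}
Suppose that either
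\begin{enumerate}
\item $M$ is a Hopf surface of class $1$ and $\hat\gw$ is the soliton of \cite{StSol}, or
\item $(M,\hat\gw)$ is a compact Bismut Hermitian-Einstein threefold with $b_1=b_2=0$.
\end{enumerate}
Then every solution to pluriclosed flow on $M$ exists on $[0,\infty)$ and converges, in the sense of Theorem \ref{t:main}, to a constant multiple of $\hat\gw$.
\end{cor}

Case (1) is the behavior conjectured for these surfaces in \cite{StGeo}. Zhang and Zhou \cite{ZZ} recently completed the classification of steady solitons on non-K\"ahler surfaces, including their uniqueness, and there are no other examples. Case (2) contains the non-flat metrics on $S^3\times S^3$ found in \cite{ALL}.

Theorem \ref{t:main} is the combination of two results. The first holds for every compact steady soliton.

\begin{thm}\label{t:conv}
Let $\hat\gw$ be a steady soliton on a compact complex manifold, and let $\gw_0\in[\hat\gw]$ be a pluriclosed metric. Suppose that for each $\gl\in[0,1]$ the solution with initial data $(1-\gl)\hat\gw+\gl\gw_0$ exists on $[0,\infty)$. Then $\Phi_{-t}^*\gw_t\to\Psi^*\hat\gw$ exponentially in $C^\infty$, for some biholomorphism $\Psi$.
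\end{thm}

The second does not require a soliton. It applies for instance to the manifolds without Bismut Hermitian-Einstein metrics constructed in \cite[\S4.3]{GJS}.

\begin{thm}\label{t:exist}
Let $(M^{2n},J)$ be a compact complex manifold with $c_1(M)=0$. A solution to pluriclosed flow whose initial Aeppli class is admissible exists on $[0,\infty)$. In particular this holds for every solution if $n=2$.
\end{thm}

Earlier global existence results off the K\"ahler setting include \cite{StBI,GJS,SW,FSV}. We have not been able to remove admissibility from Theorem \ref{t:exist}, so the question of \cite{GJS} remains open in general. By Theorem \ref{t:conv}, for initial data in the class of the soliton it is now reduced to the case $c_1=0$ of the existence conjecture \cite[Conjecture 5.2]{ST2}.

The proofs rest on a maximum principle for the linearized flow. A variation of $\gw$ within its Aeppli class is described by a $(1,0)$-form $\eta$. We show that in a suitable gauge $|\eta|^2$ is a subsolution of the heat equation, with no curvature terms (Proposition \ref{p:contraction}). Solutions which start close together therefore stay close for all time. This lets us deform the initial metric to the soliton in finitely many steps, a strategy used by Tian and Zhu \cite{TZ} for K\"ahler-Ricci flow. Applied to $\del_t\gw$, the same principle shows that the velocity of the flow has a bounded potential when $c_1=0$. We couple this potential to the one-form reduction of Streets \cite{StBI,StK} to bound the time derivative of the barrier function in the Schwarz Lemma, and this gives Theorem \ref{t:exist}.

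The maximum principle also shows that the difference of two cohomologous solutions disappears under blowdown. This determines the behavior at infinity on the following surfaces, which carry no soliton.

\begin{thm}\label{t:collapse}
Let $M$ be an Inoue surface, or a non-K\"ahler principal elliptic bundle over a curve of positive genus. For every solution $g_t$ to pluriclosed flow on $M$ there is a locally homogeneous solution $\hat g_t$ such that
\begin{align}\label{f:asymp}
|\hat\N^k(g_t-\hat g_t)|_{\hat g_t}\leq C_k\,t^{-(k+1)/2},\qquad k\geq0,\quad t\geq1.
\end{align}
Consequently, on any Inoue surface or minimal non-K\"ahler surface of Kodaira dimension $\kappa\geq0$, every solution has curvature $O(t^{-1})$. Moreover $(M,g_t/t)$ converges in the Gromov-Hausdorff sense to a circle in the Inoue case, to a point if $\kappa=0$, and to the base orbifold with a metric of constant negative curvature if $\kappa=1$.
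\end{thm}

These limits were predicted in \cite{StGeo} and \cite[Remark 5.12]{GJS}. They were known for locally homogeneous initial data \cite{Boling} and for torus-invariant data on elliptic bundles \cite{StRYM}. A conditional result for Inoue surfaces appears in \cite{SW}.

The paper is organized as follows. In \S\ref{s:bck} we fix conventions and give examples of admissible classes. In \S\ref{s:forms} we derive the maximum principle and a smoothing estimate. Theorem \ref{t:exist} is proved in \S\ref{s:exist}, and the remaining results in \S\ref{s:conv}.

\section{Background}\label{s:bck}

\subsection{Pluriclosed metrics and pluriclosed flow}

Let $(M^{2n},J)$ be a compact complex manifold. We identify a Hermitian tensor $g_{i\bar j}$ with the real form $\gw=\ii g_{i\bar j}dz^i\wedge d\bar z^j$. For a $(1,0)$-form $\ga$ we set
\begin{align*}
(B_\ga)_{i\bar j}=\del_{\bar j}\ga_i,\qquad D\ga=B_\ga+B_\ga^*,
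\end{align*}
where $b^*_{i\bar j}=\overline{b_{j\bar i}}$. As a form, $D\ga=\ii(\del\bar\ga-\delb\ga)$. The Aeppli class of a pluriclosed metric $g$ consists of the tensors $g+D\ga$. A real $(1,1)$-form is $d$-exact if and only if it equals $D\gamma$ with $\del\gamma=0$. For a complex function $\psi$ we have $(D\del\psi)_{i\bar j}=\del_i\del_{\bar j}(2\re\psi)$.

The class of a metric is never zero, since $(da)^{1,1}>0$ would imply $\int_M(da)^n>0$. Hence if $\dim H^{1,1}_A=1$, any two pluriclosed metrics are cohomologous up to a positive factor.

Let $\N$ be the Chern connection of $g$, with curvature $R$. We write
\begin{align*}
T_{ij\bar k}=\del_ig_{j\bar k}-\del_jg_{i\bar k},\qquad\theta_k=g^{i\bar j}T_{ki\bar j},\qquad S_{k\bar l}=g^{i\bar j}R_{i\bar jk\bar l},\qquad Q_{k\bar l}=T_{ki\bar j}\overline{T_{li\bar j}}.
\end{align*}
Here and below, repeated lower indices are summed in a unitary frame. The symbol $\N\ga$ denotes the $(1,0)$-part of the covariant derivative, and $(\cdot,\cdot)$ is the real part of the Hermitian inner product. Norms and traces are taken with respect to the evolving metric unless indicated otherwise. Pluriclosed flow takes the two forms \cite{ST1,ST2}
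\begin{align}\label{f:PCF}
\del_tg_{i\bar j}=\del_i\del_{\bar j}\log\det g-(D\theta)_{i\bar j}=-S_{i\bar j}+Q_{i\bar j}.
\end{align}
The second is a strictly parabolic quasilinear system with scalar principal part. We put $\Delta=g^{i\bar j}\del_i\del_{\bar j}$ and $\square=\del_t-\Delta$.

We use the regularity theory of the flow in the following form.

\begin{prop}[\cite{GJS,JS}]\label{p:reg}
Let $g_t$ solve pluriclosed flow on $[0,t_*)$, with $t_*<\infty$. Let $h$ be a Hermitian metric, and define $u\geq0$ by
\begin{align}\label{f:u}
\square u=\tr_gh,\qquad u|_{t=0}=0.
\end{align}
Then $\tr_gh+\tr_hg\leq Ce^{Cu}$. If $u$ is bounded, the solution extends past $t_*$.
\end{prop}

\begin{proof}
Let $G_t$ be the generalized Hermitian metrics associated to the solution in \cite{GJS}, and let $\Upsilon$ be the difference of the Chern connections of $G_t$ and $G_0$. By \cite[Lemma 5.4, Proposition 5.6]{GJS}, the function $f=\tr_GG_0=\tr_{G_0}G$ satisfies
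\begin{align*}
f\geq\tr_gg_0+\tr_{g_0}g,\qquad\square f\leq-|\Upsilon|^2_{g,G^{-1},G_0}+Cf\tr_gh.
\end{align*}
Since $|\del f|^2\leq f|\Upsilon|^2_{g,G^{-1},G_0}$, we get $\square(\log f-Cu)\leq0$, which gives the estimate. If $u$ is bounded, then $G_t$ is uniformly equivalent to $G_0$, and the solution extends by the higher order estimates of \cite{JS} and \cite[\S5]{GJS}.
\end{proof}

\subsection{Steady solitons}\label{ss:solitons}

Let $\hat g$ be a steady soliton, and let $X$ generate $\Phi_t$. Averaging $X$ over the compact group of holomorphic isometries of $\hat g$ does not change $\LL_X\hat g$. We therefore always assume that $X$ commutes with all holomorphic Killing fields, and we take $X=0$ if $\hat g$ is a fixed point. We denote by $\GG$ the Lie group of biholomorphisms which commute with every $\Phi_t$.

\subsection{Admissible classes}\label{ss:adm}

\begin{defn}\label{d:adm}
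An Aeppli class on $M$ is \emph{admissible} if, after pulling back to a finite unramified cover, there are a pluriclosed metric $h$ in the class and a holomorphic subbundle $\DD\subset T^{1,0}$ with the following properties.
\begin{enumerate}
\item The form $d\gw_h$ vanishes on $\DD\oplus\overline\DD$.
\item There are a Hermitian metric on $\NN=T^{1,0}/\DD$ and a $d$-exact real $(1,1)$-form $\chi$ such that the Chern curvature of $\NN$ satisfies
\begin{align*}
R^\NN(Y,\bar Y,s,\bar s)\leq\chi_{i\bar j}Y^i\overline{Y^j}\,|s|^2\qquad\text{for all }Y\in T^{1,0},\ s\in\NN.
\end{align*}
\end{enumerate}
\end{defn}

The metric $h$ need not satisfy any equation, and (1) is automatic if $\DD$ has rank at most one. Products of admissible classes are admissible. To verify (1) in higher rank we use averaging, as in \cite[Lemma 5.10]{GJS}.

\begin{lemma}\label{l:average}
Let $Z_1,\dots,Z_r$ be holomorphic $(1,0)$-vector fields whose real and imaginary parts generate a dense subgroup of a compact torus of biholomorphisms. Averaging over this torus preserves Aeppli classes. If $\gw$ is an invariant pluriclosed form and $Z=Z_a$, then $\del\delb\, i_Z\gw=0$ and $\gw(Z,\bar Z)$ is constant.
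\end{lemma}

\begin{proof}
We have $\LL_Z=\del i_Z+i_Z\del$ and $\delb i_Z+i_Z\delb=0$. For pluriclosed $\gw$ it follows that
\begin{align*}
\LL_{\bar Z}\LL_Z\gw=\del(\LL_{\bar Z}i_Z\gw)+\delb(i_{\bar Z}i_Z\del\gw).
\end{align*}
Thus $\LL_{\re Z}^2+\LL_{\im Z}^2=0$ on the finite dimensional space $H^{1,1}_A$. Both operators are skew for a torus-invariant inner product, so both vanish, and the torus acts trivially. On invariant forms $i_Z$ and $i_{\bar Z}$ commute with $\del\delb$, which gives the last claim.
\end{proof}

In each of the following examples we assume $c_1(M)=0$, and the class of \emph{every} pluriclosed metric is admissible.

\begin{ex}
Suppose $T^{1,0}$ has a Griffiths semipositive metric. A semipositive endomorphism is bounded by its trace, so we can take $\DD=0$ and let $\chi$ be the Chern-Ricci form. This covers Bismut-flat manifolds, where $T^{1,0}$ is a quotient of a flat Hermitian bundle \cite[\S3]{GJS}.
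\end{ex}

\begin{ex}\label{e:Kahler}
If $M$ is K\"ahler, each positive Aeppli class contains a K\"ahler metric \cite[Lemma 2.1]{StK}, and we take $\DD=T^{1,0}$.
\end{ex}

\begin{ex}\label{e:transverse}
Suppose $\DD$ is spanned by pointwise independent vector fields as in Lemma \ref{l:average}, and is the kernel of an exact semipositive $(1,1)$-form $\chi_0$. An invariant metric has constant coefficients along the orbits, so it satisfies (1). The form $\chi_0$ descends to a K\"ahler metric on local leaf spaces, and $\NN$ is the pullback of their tangent bundles. Hence (2) holds with $\chi=C\chi_0$. This covers principal torus bundles with $c_1(M)=0$ over any Fano or canonically polarized manifold.
\end{ex}

\begin{ex}\label{e:surfaces}
Let $M$ be a non-K\"ahler surface, which is minimal since $c_1=0$. If $\kappa\geq0$, it is finitely covered by a principal elliptic bundle over a curve of positive genus (cf.\ \cite[\S5.5]{GJS}), and we let $\DD$ be tangent to the fibers. Otherwise $M$ is of class VII with $b_2=-c_1^2=0$, and so is a Hopf or Inoue surface \cite{Tel1}. A Hopf surface is finitely covered by a primary one, which has a nowhere vanishing holomorphic vector field. An Inoue surface is a quotient of $\mathbb H\times\mathbb C$, foliated by the second factor. In all cases we obtain a line bundle $\DD$ with $c_1(\NN)=0$, and we take $\chi$ to be the curvature of $\NN$.
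\end{ex}

\section{Heat equations for one-forms}\label{s:forms}

In this section we study two heat equations for $(1,0)$-forms along pluriclosed flow. They are defined by the operators
\begin{align*}
(P\xi)_k=\N_i\N_{\bar i}\xi_k-T_{ki\bar j}(B_\xi)_{j\bar i},\qquad(L\eta)_k=\N_i\N_{\bar i}\eta_k+T_{ki\bar j}(B_\eta^*)_{j\bar i}.
\end{align*}
The operator $P$ governs the one-form reduction of \cite{StBI,StK}. The operator $L$, which is only real linear, governs the linearized flow.

\subsection{Bochner formulas}

Using $\del_kg^{p\bar j}=-g^{i\bar j}\Gamma_{ki}^p$ we find, in holomorphic coordinates,
\begin{align}\label{f:P}
(P\xi)_k=\del_k(\tr B_\xi)+g^{i\bar j}\del_{\bar j}(\del_i\xi_k-\del_k\xi_i),\qquad(L\xi)_k=(P\xi)_k+T_{ki\bar j}(D\xi)_{j\bar i}.
\end{align}

\begin{lemma}\label{l:variation}
The derivative of the right hand side of \eqref{f:PCF} in the direction $D\eta$ is $D(L\eta)$.
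\end{lemma}

\begin{proof}
If $\delta g=D\eta$, then $\delta\log\det g=2\re\tr B_\eta$, and by \eqref{f:P}
\begin{align*}
-\delta\theta_k=T_{ki\bar j}(D\eta)_{j\bar i}+g^{i\bar j}\del_{\bar j}(\del_i\eta_k-\del_k\eta_i)=(L\eta)_k-\del_k\tr B_\eta.
\end{align*}
The two terms involving $\tr B_\eta$ cancel in the variation of \eqref{f:PCF}.
\end{proof}

Formula \eqref{f:BP} below is known (cf.\ \cite[Proposition 2.4]{StK}). We need it together with the other two.

\begin{lemma}\label{l:Bochner}
Along a solution to pluriclosed flow, suppose $\del_t\eta=L\eta$ and $\del_t\xi=P\xi+\sigma$ for some $(1,0)$-form $\sigma$. Set $p=B_\eta-T_\eta$ and $q=B_\xi+T_\xi^*$, where $(T_\ga)_{i\bar j}=T_{ki\bar j}\overline{\ga_k}$. Then
\begin{align}
\square|\eta|^2&=-|\N\eta|^2-|p|^2,\label{f:BL}\\
\square|\xi|^2&=-|\N\xi|^2-|q|^2+2(\sigma,\xi),\label{f:BP}\\
\square(\xi,\eta)&=-\tfrac12(D\xi,D\eta)-(\N\xi,\N\eta)+(q,p^*)+(\sigma,\eta).\label{f:Bmixed}
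\end{align}
\end{lemma}

\begin{proof}
For a $(1,0)$-form write $\square\ga=\del_t\ga-\N_i\N_{\bar i}\ga$. We have $\del_tg^{k\bar l}=(S-Q)_{l\bar k}$ and $\N_{\bar i}\N_i\ga_k=\N_i\N_{\bar i}\ga_k+S_{k\bar l}\ga_l$. The terms containing $S$ therefore cancel, and for any two time-dependent forms
\begin{align*}
\square(\ga,\beta)=(\square\ga,\beta)+(\ga,\square\beta)-(\N\ga,\N\beta)-(B_\ga,B_\beta)-(T_\ga,T_\beta).
\end{align*}
By the definitions of $L$ and $P$, for any $\ga$,
\begin{align*}
(\square\eta,\ga)=(B_\eta,T_\ga),\qquad(\square\xi,\ga)=-(B_\xi,T_\ga^*)+(\sigma,\ga).
\end{align*}
Completing squares gives \eqref{f:BL} and \eqref{f:BP}. We also obtain
\begin{align*}
\square(\xi,\eta)=(B_\eta,T_\xi)-(B_\xi,T_\eta^*)-(T_\xi,T_\eta)-(B_\xi,B_\eta)-(\N\xi,\N\eta)+(\sigma,\eta).
\end{align*}
The first three terms add up to $(q,p^*)-(B_\xi,B_\eta^*)$. Since $(B_\xi,B_\eta)+(B_\xi,B_\eta^*)=\frac12(D\xi,D\eta)$, this is \eqref{f:Bmixed}.
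\end{proof}

\subsection{The contraction property}

\begin{prop}\label{p:contraction}
\begin{enumerate}
\item Let $g_t^\gl$, $\gl\in[0,1]$, be solutions to pluriclosed flow on a common time interval, with $g_0^\gl=g^0_0+\gl D\ga$. Let $\eta^\gl$ solve $\del_t\eta^\gl=L\eta^\gl$ along $g^\gl$, with $\eta^\gl_0=\ga$. Then $\del_\gl g^\gl=D\eta^\gl$, and $\sup_M|\eta^\gl|_{g^\gl}$ is nonincreasing in $t$.
\item If $c_1(M)=0$, then along any solution there is a $(1,0)$-form $A$ such that
\begin{align}\label{f:A}
\del_tg=DA,\qquad\del_tA=LA,\qquad|A|\leq C.
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
(1) Solutions depend smoothly on their initial data. By Lemma \ref{l:variation}, both $\del_\gl g^\gl$ and $D\eta^\gl$ solve the linearization of \eqref{f:PCF}, and they agree at $t=0$. Both are pluriclosed, so they also solve the linearization of the second, strictly parabolic, form of \eqref{f:PCF}. Hence they coincide. The monotonicity follows from \eqref{f:BL}.

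(2) The Chern-Ricci form of $g_0$ is exact, so $\del_tg|_{t=0}=DA_0$ for some $A_0$. Since $\del_tg$ solves the linearized equation, the same argument applies.
\end{proof}

\subsection{A smoothing estimate}

Next we show that a small bound on $\eta$ controls all of its derivatives at a later time. It is important that regularity is assumed for only one solution of the family, and that the injectivity radius plays no role. The proof uses a shrinking domain, as in the abstract Cauchy-Kovalevskaya theorem \cite{Nishida}.

\begin{prop}\label{p:smoothing}
Let $g^\gl_t$, $(\gl,t)\in[0,1]^2$, be a smooth family of solutions to pluriclosed flow, and let $\eta^\gl_t$ be a smooth family of $(1,0)$-forms with
\begin{align*}
\del_\gl g^\gl=D\eta^\gl,\qquad\del_t\eta^\gl=L\eta^\gl,\qquad|\eta^\gl|_{g^\gl}\leq\eps.
\end{align*}
Suppose the $j$-th covariant derivatives of the Chern curvature and torsion of $g^0$ are bounded by $K_j$, for $j\geq0$. If $\eps\leq\eps_0$, then for all $\gl$ and $k$
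\begin{align*}
\|\eta_1^\gl\|_{C^k(g^0_1)}\leq C_k\eps.
\end{align*}
Each of the constants $\eps_0,C_k$ depends only on $n$ and finitely many $K_j$.
\end{prop}

\begin{proof}
Pull back by the exponential maps of $g^0_0$. This gives Euclidean balls of a definite radius on which $g^0_t$ is uniformly positive, and $g^0_t$ and $J$ have bounded derivatives of every order. We compute all norms in these charts. Let $\|\cdot\|_{k,s,t}$ be the parabolic $C^{k+1/2}$ norm on $M\times[t-s,t]$, with each term of order $j$ weighted by $s^{j/2}$. It is nondecreasing in $s$. Put
\begin{align*}
s(\gl,t)=\tfrac12\left(t-\tfrac\gl2\right),\qquad\nu(\gl)=\sup_{\gl/2<t\leq1}\|g^\gl-g^0\|_{1,s(\gl,t),t}.
\end{align*}
Fix $\delta>0$ so small that $\nu(\gl)\leq\delta$ implies $\frac12g^0\leq g^\gl\leq2g^0$ for $t>\gl/2$.

Suppose $\nu(\mu)\leq\delta$, and write $s=s(\mu,t)$. The operator $L$ has scalar principal part, and its coefficients involve only the metric and its first derivatives. The bound on $\nu(\mu)$, used at the times $t$ and $t-s$, controls these coefficients in $C^{1/2}$ at scale $\sqrt s$ on $M\times[t-\frac32s,t]$. The interior Schauder estimates give $\|\eta^\mu\|_{2,s,t}\leq C\eps$, and hence
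\begin{align*}
\|D\eta^\mu\|_{1,s(\mu,t),t}\leq C\eps\,s(\mu,t)^{-1/2}.
\end{align*}
Now suppose $\nu\leq\delta$ on $[0,\gl)$. For $\mu<\gl$ and $t>\gl/2$ we have $s(\mu,t)=s(\gl,t)+(\gl-\mu)/4$. Integrating in $\mu$ yields
\begin{align*}
\nu(\gl)\leq2C\eps\int_0^\gl(\gl-\mu)^{-1/2}d\mu\leq4C\eps\leq\tfrac12\delta,
\end{align*}
provided $\eps_0$ is small. By smoothness of the family, $\nu(\gl')\leq\nu(\gl)+O(\gl'-\gl)$ for $\gl'>\gl$. Since $\nu(0)=0$, it follows that $\nu\leq\delta$ on $[0,1]$.

In particular, on $M\times[\frac34,1]$ every $g^\gl$ is uniformly positive and bounded in $C^{3/2}$. Schauder estimates for \eqref{f:PCF} then bound all derivatives of $g^\gl$ on $M\times[\frac78,1]$. The linear estimates for $\eta^\gl$ finish the proof.
\end{proof}

\section{Global existence}\label{s:exist}

In this section $c_1(M)=0$, and $g_t$ is a solution to pluriclosed flow with $A$ as in \eqref{f:A}. By Proposition \ref{p:reg} we have to bound the function $u$, and we do this by estimating $\del_tu$. The method is modeled on the scalar curvature estimate for K\"ahler-Ricci flow (cf.\ \cite{SesumTian}). We use that if $\square v=\tr_g\chi$ for a fixed real form $\chi$, then
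\begin{align}\label{f:vdot}
\square\,\del_tv=-(DA,\chi+\ii\del\delb v).
\end{align}

\subsection{Exact forms}

The first step shows that exact curvature terms in the Schwarz Lemma are harmless in finite time, whatever their sign.

\begin{lemma}\label{l:exact}
Let $\chi$ be a $d$-exact real $(1,1)$-form, and let $\square v=\tr_g\chi$ with $v|_{t=0}=0$. Then $|\del_tv|\leq C$.
\end{lemma}

\begin{proof}
Write $\chi=D\gamma$ with $\del\gamma=0$. Solve $\square\psi=\tr B_\gamma$ with $\psi|_{t=0}=0$, and put $\xi=\gamma+\del\psi$. Then $v=2\re\psi$ and $\chi+\ii\del\delb v=D\xi$. By \eqref{f:P} we have $\del_t\xi=\del\tr B_\xi=P\xi$. Apply Lemma \ref{l:Bochner} with $\eta=A$ and $\sigma=0$. Together with \eqref{f:vdot} it gives
\begin{align*}
\square\big(\del_tv-2(\xi,A)\big)=2(\N\xi,\N A)-2(q,p^*).
\end{align*}
By \eqref{f:BL} and \eqref{f:BP}, the two functions $\pm(\del_tv-2(\xi,A))+|\xi|^2+|A|^2$ are subsolutions of the heat equation. Since $2|(\xi,A)|\leq|\xi|^2+|A|^2$, the maximum principle bounds $\pm\del_tv$.
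\end{proof}

\begin{lemma}\label{l:torsion}
Let $h$ be as in Definition \ref{d:adm}, with Chern torsion $T^h$. On any finite time interval,
\begin{align}\label{f:torsion}
|T^h|_g\leq C\tr_gh.
\end{align}
\end{lemma}

\begin{proof}
If $\NN=0$ then $T^h=0$. Otherwise, let $\pi:T^{1,0}\to\NN$ be the projection, a nowhere vanishing holomorphic section of $T^*_{1,0}\otimes\NN$. As in Lemma \ref{l:Bochner} the terms containing $S$ cancel in $\square|\pi|^2$, and $Q\geq0$. Thus
\begin{align*}
\square|\pi|^2\leq-|\N\pi|^2+R^\NN(\del_i,\del_{\bar i},\pi\del_k,\overline{\pi\del_k})\leq-|\N\pi|^2+|\pi|^2\tr_g\chi.
\end{align*}
Since $|\del|\pi|^2|\leq|\pi||\N\pi|$, we get $\square(\log|\pi|^2-v)\leq0$. By Lemma \ref{l:exact}, $|\pi|^2\leq Ce^{Ct}$.

At a point choose an $h$-unitary coframe $\varphi^1,\dots,\varphi^n$ whose first $r$ elements span the annihilator of $\DD$. Then $|\varphi^a|_g\leq C|\pi|$ for $a\leq r$, and $|\varphi^i|_g^2\leq\tr_gh$ for all $i$. By condition (1), every monomial of $T^h$ contains a factor $\varphi^a$ or $\bar\varphi^a$ with $a\leq r$. The coefficients are bounded, and \eqref{f:torsion} follows.
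\end{proof}

\subsection{The barrier estimate}

\begin{proof}[Proof of Theorem \ref{t:exist}]
We may pass to the cover in Definition \ref{d:adm}. Suppose the solution exists on $[0,t_*)$ with $t_*<\infty$, and let $u$ solve \eqref{f:u} for the metric $h$ of that definition. Constants may depend on $t_*$.

We first construct a barrier. Taking the trace of \eqref{f:PCF}, the function $F=\log(\det g/\det h)$ satisfies $\square F\geq|T|^2-C\tr_gh$. Also $F\leq C(1+u)$ by Proposition \ref{p:reg}. For large $C_1$, the function $W=F+C_1(1+t+u)$ therefore satisfies
\begin{align}\label{f:W}
\square W\geq1+\tr_gh+|T|^2,\qquad1\leq W\leq C(1+u),
\end{align}
the lower bound coming from the maximum principle.

Next we relate $u$ to a one-form. Since $h$ is cohomologous to $g_0$, we can write $h-g=D\ga$ with $\del_t\ga=-A$. Solve $\square\psi=\tr B_\ga$ with $\psi|_{t=0}=0$, and put $\xi=\ga+\del\psi$. Then $u=2\re\psi+nt$, so that
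\begin{align}\label{f:hu}
h+\ii\del\delb u=g+D\xi.
\end{align}
We have $\del_{\bar j}(\del_i\ga_k-\del_k\ga_i)=(T^h-T)_{ik\bar j}$. Hence \eqref{f:P} gives
\begin{align*}
\del_t\xi=P\xi+\sigma,\qquad\sigma_k=g^{i\bar j}T^h_{ki\bar j}-\theta_k-A_k.
\end{align*}
By \eqref{f:A}, \eqref{f:torsion} and \eqref{f:W}, we have $|\sigma|\leq C\,\square W$.

Fix $t_1<t_*$, and let
\begin{align*}
\Lambda=\Lambda(t_1)=1+\max_{M\times[0,t_1]}u,\qquad m=\max_{M\times[0,t_1]}|\xi|.
\end{align*}
We work on $[0,t_1]$, with constants independent of $t_1$. By \eqref{f:BP}, $\square(|\xi|^2-CmW)\leq0$. Thus $m^2\leq C+Cm\Lambda$, and so $m\leq C\Lambda$. Now consider
\begin{align*}
H=\del_tu-2(\xi,A)+\Lambda^{-1}|\xi|^2+(\Lambda+1)|A|^2.
\end{align*}
Using \eqref{f:vdot}, \eqref{f:hu} and Lemma \ref{l:Bochner} with $\eta=A$, we obtain
\begin{align*}
\square H={}&-\tr DA+2(\N\xi,\N A)-2(q,p^*)-2(\sigma,A)+2\Lambda^{-1}(\sigma,\xi)\\
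&-\Lambda^{-1}\big(|\N\xi|^2+|q|^2\big)-(\Lambda+1)\big(|\N A|^2+|p|^2\big)\\
\leq{}&-\tr DA-|p|^2+C|\sigma|.
\end{align*}
Moreover $\tr DA=2\re\tr p+2(\theta,A)$, so $-\tr DA-|p|^2\leq n+C|T|$. Therefore $\square H\leq C\,\square W$. Since $H\leq C\Lambda$ at $t=0$, the maximum principle and \eqref{f:W} give $H\leq C\Lambda$. We conclude that
\begin{align*}
\del_tu\leq H+2|\xi||A|\leq C\Lambda(t_1)\qquad\text{on }M\times[0,t_1].
\end{align*}
As $t_1$ is arbitrary, $\Lambda(t)\leq1+C\int_0^t\Lambda$. By Gronwall's inequality $u$ is bounded, and the solution extends by Proposition \ref{p:reg}. The statement for $n=2$ follows from Examples \ref{e:Kahler} and \ref{e:surfaces}.
\end{proof}

\begin{rmk}
Admissibility enters only through \eqref{f:torsion}. For a general class one has just $|T^h|_g\leq C(\tr_gh)^{3/2}$, which is too weak for this argument.
\end{rmk}

\section{Behavior at infinity}\label{s:conv}

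In \S\ref{ss:local} we prove exponential stability of a steady soliton within its Aeppli class. In \S\ref{ss:global} we make this global using the results of \S\ref{s:forms}, and in \S\ref{ss:collapse} we treat the collapsing surfaces.

\subsection{Local stability}\label{ss:local}

Local stability of pluriclosed solitons has been studied by Lee \cite{Lee}, using the second variation of Perelman's functional. We give a direct proof of the statement that we need.

Fix a steady soliton $\hat g$, with $\Phi_t$ and $\GG$ as in \S\ref{ss:solitons}, and write $\|\cdot\|$ for the $C^4(\hat g)$ norm. For a solution $g_t$ put $\FF_t(g_0)=\Phi_{-t}^*g_t$. This local semiflow fixes $\hat g$ and commutes with $\GG$. We say that $g_0$ is \emph{attracted} if $g_t$ exists for all time and
\begin{align*}
\FF_t(g_0)=\Psi^*\hat g+D\ga_t,
\end{align*}
where $\Psi\in\GG$ and $\ga_t\to0$ exponentially in $C^\infty$. This property is invariant under $\GG$, and it holds for $g_0$ if it holds for some $g_t$.

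Similarly, put $E_t\eta_0=\Phi_{-t}^*\eta_t$, where $\del_t\eta=L\eta$ along $\Phi_t^*\hat g$. By \eqref{f:BL}, $E_t$ is a semigroup of contractions of $C^0(\hat g)$. Let
\begin{align*}
\PP=\{\eta\ :\ \N\eta=0\text{ and }B_\eta=T_\eta\text{ with respect to }\hat g\}.
\end{align*}

\begin{lemma}\label{l:linear}
\begin{enumerate}
\item The real vector space $\PP$ is finite dimensional. There is a smooth map $\eta\mapsto\Psi_\eta$ from $\PP$ to $\GG$, with $\Psi_0=\mathrm{id}$, such that $\Psi_\eta^*\hat g=\hat g+D(\eta+O(\|\eta\|^2))$ as $\eta\to0$, the error being measured in any $C^k$.
\item There are numbers $\delta_t\to0$ such that $\dist_{C^4}(E_t\ga,\PP)\leq\delta_t\|\ga\|_{C^0}$ for all $\ga$ and all $t\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\eta\in\PP$, the vector field $Y^k=\hat g^{k\bar l}\overline{\eta_l}$ is holomorphic, so $\PP$ is finite dimensional. Furthermore
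\begin{align*}
(\LL_Y\hat g)_{i\bar j}=Y^k\hat T_{ki\bar j}+\del_i(\hat g_{k\bar j}Y^k)=(T_\eta+B_\eta^*)_{i\bar j}=(D\eta)_{i\bar j}.
\end{align*}
This tensor is real. Hence $\im Y$ is a holomorphic Killing field, and $\LL_{\re Y}\hat g=D\eta$. By our normalization $X$ commutes with $\im Y$, and since $X$ preserves $J$ it commutes with $\re Y$. Then $\Psi_\eta=\exp(\re Y)$ lies in $\GG$, and $\Psi_\eta^*\hat g=\hat g+D\int_0^1\Psi_{s\eta}^*\eta\,ds$.

(2) By parabolic regularity the maps $E_t:C^0\to C^k$ are uniformly bounded for $t\geq1$. Each orbit is thus precompact in $C^\infty$. Let $\eta$ be a limit point of $E_t\ga$ as $t\to\infty$. Since $\|E_t\ga\|_{C^0}$ is monotone, $\|E_t\eta\|_{C^0}$ is constant in $t$. The strong maximum principle applied to \eqref{f:BL} shows that $\eta\in\PP$. So $\dist_{C^4}(E_t\ga,\PP)\to0$ for each $\ga$. These functions of $\ga$ are uniformly Lipschitz on $C^0$, and so converge uniformly on the image of the unit ball under the compact operator $E_1$. This gives the claim.
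\end{proof}

\begin{prop}\label{p:local}
There is $\eps_1>0$ such that $\hat g+D\ga$ is attracted whenever $\|\ga\|\leq\eps_1$.
\end{prop}

\begin{proof}
Fix $N\geq2$ with $\delta_{N-1}\leq\frac1{16}$. If $\eps_1$ is small, then by continuous dependence the solutions $g^\gl$ starting at $\hat g+\gl D\ga$ exist on $[0,N+1]$ and stay close to $g^0_t=\Phi_t^*\hat g$. Let $\eta^\gl$ be as in Proposition \ref{p:contraction}, and put $\tilde\eta=\int_0^1\eta^\gl d\gl$. Then $g^1=g^0+D\tilde\eta$ and $|\tilde\eta|_{g^0}\leq2\|\ga\|$.

By Proposition \ref{p:smoothing}, on $[1,N+1]$ both $\eta^\gl$ and $g^\gl-g^0$ are $O(\|\ga\|)$ in every $C^k$. On this interval $\tilde\eta$ therefore solves $\del_t\tilde\eta=L\tilde\eta+O(\|\ga\|^2)$ along $g^0$, and so
\begin{align*}
\FF_N(\hat g+D\ga)=\hat g+D\big(E_{N-1}\Phi_{-1}^*\tilde\eta_1+O(\|\ga\|^2)\big).
\end{align*}
By Lemma \ref{l:linear}(2), there is $\zeta_1\in\PP$ within $\frac18\|\ga\|$ of $E_{N-1}\Phi_{-1}^*\tilde\eta_1$. By Lemma \ref{l:linear}(1), the right hand side above equals $\Psi_{\zeta_1}^*\hat g+D\ga'$ with $\|\ga'\|\leq\frac14\|\ga\|$. As $\Psi_{\zeta_1}$ is close to the identity,
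\begin{align*}
\FF_N(\hat g+D\ga)=\Psi_{\zeta_1}^*(\hat g+D\ga_1),\qquad\|\ga_1\|\leq\tfrac12\|\ga\|,\qquad\|\zeta_1\|\leq C\|\ga\|.
\end{align*}
Iterating, the solution exists for all time, and
\begin{align*}
\FF_{jN}(\hat g+D\ga)=\Theta_j^*(\hat g+D\ga_j),\qquad\Theta_j=\Psi_{\zeta_j}\circ\dots\circ\Psi_{\zeta_1},\qquad\|\ga_j\|+\|\zeta_j\|\leq C2^{-j}.
\end{align*}
The $\Theta_j$ converge in the Lie group $\GG$ to some $\Psi$. Summing the increments given by Lemma \ref{l:linear}(1), we find $\Theta_j^*\hat g=\Psi^*\hat g+D(O(2^{-j}))$ in every $C^k$. Finally, the bound on $\tilde\eta$ shows that $\FF_t(\hat g+D\ga_j)=\hat g+D(O(2^{-j}))$ in every $C^k$, for $t\in[1,N+1]$. Thus $\hat g+D\ga$ is attracted.
\end{proof}

\subsection{Global convergence}\label{ss:global}

\begin{proof}[Proof of Theorem \ref{t:conv}]
Write $g_0=\hat g+D\ga$, and let $g^\gl,\eta^\gl$ be as in Proposition \ref{p:contraction}, with $g^0_0=\hat g$. There is a constant $\ell$ such that $|\eta^\gl|_{g^\gl}\leq\ell$ on $M\times[0,\infty)$ for all $\gl$. We claim there is $\delta>0$, depending only on $\hat g$ and $\ell$, with the following property: if $g_0^\gl$ is attracted and $\gl\leq\mu\leq\min(\gl+\delta,1)$, then $g_0^\mu$ is attracted. Since $\hat g$ is attracted, the theorem follows in finitely many steps.

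Suppose then that $\FF_t(g_0^\gl)\to\Psi^*\hat g$. Bounds on curvature and torsion are invariant under biholomorphisms. So for large $t_0$, the solution $g^\gl$ on $[t_0-1,t_0]$ satisfies the finitely many bounds required for $k=4$ in Proposition \ref{p:smoothing}, with constants depending only on $\hat g$. Apply that proposition to the family $s\mapsto g^{\gl+s(\mu-\gl)}$, with $\eps=\ell\delta$. It yields
\begin{align*}
g^\mu_{t_0}=g^\gl_{t_0}+D\beta,\qquad\|\beta\|_{C^4(g^\gl_{t_0})}\leq C\ell\delta,
\end{align*}
where $C$ depends only on $\hat g$. Let $\Theta=(\Psi\circ\Phi_{t_0})^{-1}\in\GG$. Then $\Theta^*g^\gl_{t_0}=\hat g+D\beta'$, where $\beta'\to0$ smoothly as $t_0\to\infty$. Hence
\begin{align*}
\Theta^*g^\mu_{t_0}=\hat g+D(\beta'+\Theta^*\beta),\qquad\|\beta'+\Theta^*\beta\|\leq2C\ell\delta,
\end{align*}
for $t_0$ large. If $2C\ell\delta\leq\eps_1$, this metric is attracted by Proposition \ref{p:local}, and so is $g_0^\mu$.
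\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Existence and convergence follow from Theorems \ref{t:exist} and \ref{t:conv}. If $g_0$ is itself a steady soliton, there are biholomorphisms $\Theta_t$ with $\Theta_t^*g_0\to\Psi^*\hat g$. These maps are uniformly bi-Lipschitz, so a subsequence converges to a biholomorphism $\Theta$ with $\Theta^*g_0=\Psi^*\hat g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
In both cases $b_2=0$, so $c_1=0$. It suffices to show that $[\hat\gw]$ is admissible and spans $H^{1,1}_A$.

(1) Admissibility is Example \ref{e:surfaces}. On a compact surface, the exact real $(1,1)$-forms modulo the image of $\ii\del\delb$ form a space of dimension at most one \cite{Tel2}. As $b_2=0$, the Bott-Chern group $H^{1,1}_{BC}$ and its dual $H^{1,1}_A$ have dimension at most one.

(2) We use the following structure from \cite{ABLS}. There is a holomorphic vector field $Z$ of constant nonzero length, whose real and imaginary parts are commuting Killing fields. The foliation they span has a transverse K\"ahler form. The $(1,0)$-form $\mu$ metrically dual to $Z$, normalized by $\mu(Z)=1$, has basic differential of type $(1,1)$. Since $b_2=0$ the transverse K\"ahler form is exact, so Example \ref{e:transverse} gives admissibility.

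Let $\gw$ be a real pluriclosed form. By Lemma \ref{l:average} we may assume that it is invariant and, after subtracting a multiple of $\hat\gw$, that $\gw(Z,\bar Z)=0$. Then
\begin{align*}
\gw=\mu\wedge\bar\gamma+\bar\mu\wedge\gamma+\gw',
\end{align*}
where $\gw'$ is basic and $\gamma$ is a basic $(1,0)$-form with $\del\delb\gamma=0$. The transverse $\del\delb$-lemma \cite{EK} applies to this foliation. It implies that a $\del\delb$-closed basic form is closed modulo $\del$ and $\delb$ of basic forms. Since $b_1=0$, closed $(1,0)$-forms vanish, and so $\gamma=\del\psi$ with $\psi$ basic. As $\bar\mu\wedge\del\psi=\psi\,d\bar\mu-\del(\psi\bar\mu)$, the form $\gw$ is cohomologous to a basic form, and hence to a closed one. The latter is exact because $b_2=0$.
\end{proof}

\subsection{Collapsing on complex surfaces}\label{ss:collapse}

\begin{proof}[Proof of Theorem \ref{t:collapse}]
We first find a model solution in the class of $g_0$, of the form
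\begin{align}\label{f:model}
\hat\gw_t=x(t)\,\ii\zeta\wedge\bar\zeta+a\,\ii\mu\wedge\bar\mu,
\end{align}
where $a>0$ is constant and $\zeta,\mu$ is a local coframe with constant structure coefficients. Such solutions were studied in \cite{Boling}. The equations for them below follow from \eqref{f:PCF} and the identity $\del\gw=\theta\wedge\gw$ on surfaces.

\emph{Elliptic bundles.} We follow \cite[\S5.5]{GJS}. Let $\gw_\Sigma=\ii\zeta\wedge\bar\zeta$ be a metric on the base with Ricci form $-\kappa\gw_\Sigma$. We take $\zeta$ to be a constant multiple of $dz$ if $\kappa=0$, and of $dz/\im z$ if $\kappa=1$. By Lemma \ref{l:average}, the class contains the sum of a basic form and $a\ii\mu\wedge\bar\mu$, where $\mu$ is a $(1,0)$ connection form. Adding $\del\psi$ to $\mu$, with $\psi$ basic, changes the class of $a\ii\mu\wedge\bar\mu$ only by that of a basic form. So we may assume $d\mu=c\,\gw_\Sigma$ with $c$ constant. Here $c\neq0$ since $M$ is not K\"ahler. Hence all basic two-forms are exact, $c_1(M)=0$, and the class contains \eqref{f:model} with $x(0)=1$. We find
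\begin{align*}
\theta=-\ii\,a\bar c\,x^{-1}\mu,\qquad x'=\kappa+2a|c|^2x^{-1}.
\end{align*}
Thus $x/t\to1$ if $\kappa=1$, and $x$ is comparable to $\sqrt t$ if $\kappa=0$.

\emph{Inoue surfaces.} As in the proof of Corollary \ref{c:main}(1), $H^{1,1}_A$ is one dimensional. So a multiple of any metric \eqref{f:model} lies in the class of $g_0$. On $\mathbb H\times\mathbb C$, with coordinates $(z,w)$, put $y=\im z$ and $\zeta=dz/y$. We use the metrics of Tricerri and Vaisman (cf.\ \cite{TW}). For type $S_M$,
\begin{align*}
\mu=\sqrt y\,dw,\qquad d\mu=\tfrac12\im\zeta\wedge\mu,\qquad\theta=\frac{\zeta}{2\ii},\qquad x'=\frac34.
\end{align*}
For types $S^\pm$, let $\mu=dw-(\im w-m\log y-b(t))\zeta$. Here $b$ is real with $b(0)=0$, and the real constant $m$ is determined by $M$ and vanishes for $S^-$. Then $d\mu=\zeta\wedge(\im\mu-m\im\zeta)$, and
\begin{align*}
\theta=\frac{\zeta-max^{-1}\mu}{2\ii},\qquad x'=1+\frac{m^2a}{2x},\qquad b'=-\frac m{4x}.
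\end{align*}

In every case, the unitary coframe $\sqrt x\,\zeta,\sqrt a\,\mu$ has structure coefficients which are constant in space and $O(t^{-1/2})$. The torsion and curvature of $\hat g_t$, and their covariant derivatives, are homogeneous polynomials in these coefficients. So for $t_0\geq1$ the rescaled solutions $t_0^{-1}\hat g_{t_0(1+t)}$, $t\in[0,1]$, satisfy the bounds of Proposition \ref{p:smoothing} uniformly in $t_0$.

Join $\hat g_0$ to $g_0$ by a segment. By Theorem \ref{t:exist} the corresponding solutions $g^\gl$ exist for all time, and by Proposition \ref{p:contraction} we have $|\eta^\gl|_{g^\gl}\leq\ell$. The rescaling replaces $(g^\gl,\eta^\gl)$ by $t_0^{-1}(g^\gl,\eta^\gl)$, and so replaces $\ell$ by $\ell t_0^{-1/2}$. For large $t_0$ we can apply Proposition \ref{p:smoothing} with $\eps=\ell t_0^{-1/2}$. Integrating $D\eta^\gl$ in $\gl$ and scaling back gives \eqref{f:asymp} at time $2t_0$.

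The curvature bound follows at once. By \eqref{f:asymp}, the metrics $g_t$ and $\hat g_t$ are bi-Lipschitz with constant tending to $1$, so their blowdowns have the same Gromov-Hausdorff limit. For Inoue surfaces this is a circle \cite{Boling}. For elliptic bundles, \eqref{f:model} shows that it is a point if $\kappa=0$, and $(\Sigma,\gw_\Sigma)$ if $\kappa=1$.

A general minimal non-K\"ahler surface with $\kappa\geq0$ is the quotient of such a bundle by a finite group $\Gamma$ acting freely, and we apply the above to the lifted solution. If $\kappa=1$, then $\Gamma$ preserves the fibration and acts on $\Sigma$ by isometries, and the limit is $\Sigma/\Gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABLS} V. Apostolov, G. Barbaro, K.-H. Lee and J. Streets, \emph{Rigidity results for non-K\"ahler Calabi-Yau geometries on threefolds}, arXiv:2408.09648.

\bibitem{ALL} V. Apostolov, A. Lahdili and K.-H. Lee, \emph{Pluriclosed 3-folds with vanishing Bismut Ricci form: general theory in the quasi-regular case}, arXiv:2601.04937.

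\bibitem{Barbaro} G. Barbaro, \emph{Bismut Hermitian Einstein metrics and the stability of the pluriclosed flow}, arXiv:2307.10207.

\bibitem{Boling} J. Boling, \emph{Homogeneous solutions of pluriclosed flow on closed complex surfaces}, arXiv:1404.7106.

\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).

\bibitem{EK} A. El Kacimi-Alaoui, \emph{Op\'erateurs transversalement elliptiques sur un feuilletage riemannien et applications}, Compositio Math. 73 (1990).

\bibitem{FSV} E. Fusi, J. Stanfield and L. Vezzoni, \emph{Long-time existence of the pluriclosed flow on some fibrations}, arXiv:2606.23540.

\bibitem{GJS} M. Garcia-Fernandez, J. Jordan and J. Streets, \emph{Non-K\"ahler Calabi-Yau geometry and pluriclosed flow}, arXiv:2106.13716. Numbering refers to the version of June 2021.

\bibitem{Flat} \emph{Global stability of the pluriclosed flow on compact Bismut flat manifolds}, arXiv:2612.39715.

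\bibitem{JS} J. Jordan and J. Streets, \emph{On a Calabi-type estimate for pluriclosed flow}, Adv. Math. 366 (2020).

\bibitem{Lauret} J. Lauret, \emph{Compact homogeneous complex manifolds}, arXiv:2608.30747.

\bibitem{Lee} K.-H. Lee, \emph{Dynamical stability of pluriclosed and generalized Ricci solitons}, arXiv:2504.12525.

\bibitem{Nishida} T. Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. 12 (1977).

\bibitem{SesumTian} N. Sesum and G. Tian, \emph{Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).

\bibitem{StBI} J. Streets, \emph{Pluriclosed flow, Born-Infeld geometry, and higher integrability results for generalized K\"ahler manifolds}, Comm. Partial Differential Equations 41 (2016).

\bibitem{StSol} J. Streets, \emph{Classification of solitons for pluriclosed flow on complex surfaces}, arXiv:1802.00170.

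\bibitem{StGeo} J. Streets, \emph{Pluriclosed flow and the geometrization of complex surfaces}, arXiv:1808.09490.

\bibitem{StRYM} J. Streets, \emph{Ricci-Yang-Mills flow on surfaces and pluriclosed flow on elliptic fibrations}, Adv. Math. 394 (2022).

\bibitem{StK} J. Streets, \emph{Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.

\bibitem{ST1} J. Streets and G. Tian, \emph{A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010).

\bibitem{ST2} J. Streets and G. Tian, \emph{Regularity results for pluriclosed flow}, Geom. Topol. 17 (2013).

\bibitem{SU} J. Streets and Y. Ustinovskiy, \emph{Classification of generalized K\"ahler-Ricci solitons on complex surfaces}, arXiv:1907.03819.

\bibitem{SW} J. Streets and X. Wang, \emph{Pluriclosed flow on Oeljeklaus-Toma manifolds}, arXiv:2512.11246.

\bibitem{Tel1} A. Teleman, \emph{Projectively flat surfaces and Bogomolov's theorem on class $VII_0$ surfaces}, Internat. J. Math. 5 (1994).

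\bibitem{Tel2} A. Teleman, \emph{The pseudo-effective cone of a non-K\"ahlerian surface and applications}, Math. Ann. 335 (2006).

\bibitem{TZ} G. Tian and X. Zhu, \emph{Convergence of the K\"ahler-Ricci flow on Fano manifolds}, J. Reine Angew. Math. 678 (2013).

\bibitem{TW} V. Tosatti and B. Weinkove, \emph{The Chern-Ricci flow on complex surfaces}, Compos. Math. 149 (2013).

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem{ZZ} J. Zhang and K. Zhou, \emph{On compact steady pluriclosed soliton surfaces}, arXiv:2608.30638.

\end{thebibliography}

\end{document}
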